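\documentclass[11pt,leqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\R{\mathbb R}
\def\K{\mathcal K}\def\HH{\mathcal H}\def\SS{\mathcal S}
\def\la{\lambda}\def\eps{\varepsilon}\def\inv{^{-1}}
\begin{document}

\title{Freeness of Kauffman tangle modules of 3-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The algebra of tangles in the solid torus, modulo Kauffman skein relations, is free over any ground ring. We determine all compact oriented 3-manifolds without boundary spheres for which the module of tangles has this property, and we give a basis of cables of geodesics. A closed 3-manifold has a free module if and only if it is hyperbolic or spherical. The same results hold for the HOMFLYPT relations.
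\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The aim of this paper is to decide which 3-manifolds have a free Kauffman skein module, and to find a basis whenever one exists.

Goodman and Hauschild \cite{GH} identified the affine Birman--Wenzl--Murakami algebra with the algebra of tangles in the solid torus, modulo Kauffman skein relations. They proved that it is free over any ground ring, with a basis indexed by homotopy data. The multiplication is special to thickened surfaces, but the module $\K(M,P)$ is defined for any compact oriented 3-manifold $M$ with a finite set $P$ of marked boundary points. Our main result, Theorem~\ref{main}, extends the freeness theorem as far as it remains true. Suppose that no component of $\partial M$ is a sphere. Then $\K(M,P)$ is free over every ground ring if and only if
\begin{equation}\tag{$*$}\label{star}
\parbox{.82\textwidth}{$\pi_2(M)=0$, and each subgroup $\Z^2\subseteq\pi_1(M)$ is conjugate into the fundamental group of a boundary torus disjoint from $P$.}
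\end{equation}
In that case there is a basis with one tangle of each homotopy type. Otherwise the generic module has torsion. Condition \eqref{star} holds for handlebodies, for closed hyperbolic manifolds and for spherical space forms. It also holds for hyperbolic link exteriors when $P=\emptyset$.

Bases were known for the solid torus \cite{Tu,GH}, for thickened surfaces \cite{P1,Li,MPS}, and for lens spaces: see Cornwell \cite{Co} for the HOMFLYPT relations and Mroczkowski \cite{Mr} for the Kauffman relations in $L(p,1)$. For more general manifolds, Kalfagianni and Lin \cite{KL}, Kalfagianni \cite{Kal} and Kaiser \cite{Kai} obtained results on power series invariants and completed modules. What was missing is a set of standard links to which every link can be reduced by \emph{finitely many} skein moves. Kalfagianni asked for such a set (see \cite{Kal} and \cite[Question~1]{Co}), and Przytycki \cite[Conjecture~IX.4.6]{P2} conjectured freeness for a class of manifolds that includes the non-Haken hyperbolic and spherical ones. Our results settle both problems for hyperbolic and spherical manifolds.

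The usual reduction is an induction on crossings in a projection to a surface. We use length instead. A shortest tangle outside a given submodule turns out to be a cable of geodesics, and this reduces the problem to closed braids in solid tori.

Two things are not done here. We give no analogue of the presentation by generators and relations in \cite{GH}. Also, the torsion that we find disappears when the skein parameter $z$ is inverted. So Przytycki's conjecture, in which $z$ is invertible, remains open for Seifert manifolds that violate \eqref{star}.

The paper is arranged as follows. Section~2 contains the definitions. In Section~3 we prove the reduction to geodesic cables, for any metric with strictly convex boundary. Section~4 gives spanning sets for closed braids, which are used in Section~5 to choose one cable of each homotopy type. Section~6 treats linear independence and torsion, and the main results are collected in Section~7.

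We mention the origin of several ideas. The independence proof adapts the method of \cite{KL,Kal,Kai}. The density argument in Section~3 is an elementary form of one for stationary varifolds \cite{AA}. Geodesics have been related to Hecke algebras of surfaces in \cite{HTY,HKTY}. Torsion caused by spheres appears in \cite{P2,GZ}, its relation to string topology in \cite{Kai}, and nonvanishing results akin to ours in \cite{Ab,CG}. Our torsion in toroidal Seifert homology spheres appears to conflict with the free choice of initial values asserted for such manifolds in \cite{KL,Kal}. We do not rely on those statements.

\section{The Kauffman tangle module}

\subsection{Definition}
Throughout, $M$ is a compact connected oriented 3-manifold with no sphere in its boundary, and $P\subseteq\partial M$ consists of an even number of framed points. A \emph{tangle} is a properly embedded, framed, unoriented compact 1-manifold with boundary $P$.

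Let $R$ be a commutative ring with elements $\la,z,\delta$, where $\la$ is invertible and $\la\inv-\la=z(\delta-1)$. The generic such ring is
$$\varLambda=\Z[\la^{\pm1},z,\delta]/\langle\la\inv-\la-z(\delta-1)\rangle .$$

\begin{definition}
The \emph{Kauffman tangle module} $\K_R(M,P)$ is the free $R$-module on isotopy classes of tangles, modulo the following relations.
\begin{enumerate}
\item $T_+-T_-=z(T_\infty-T_0)$. Here $T_\pm$ differ at one crossing. For local orientations making the crossing of $T_+$ positive, $T_0$ is the oriented smoothing and $T_\infty$ the other one.
\item A positive curl multiplies a tangle by $\la$.
\item $T\sqcup\bigcirc=\delta T$.
\end{enumerate}
\end{definition}

These are the relations of \cite{GH}. We write $\K=\K_\varLambda(M,P)$, so that $\K_R(M,P)=\K\otimes_\varLambda R$.

\begin{definition}
The \emph{type} of a tangle consists of the homotopy classes of its arcs relative to $P$, and the multiset of nontrivial unoriented free homotopy classes of its closed components.
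\end{definition}

Put $\eps(T)=\delta^k\,\mathrm{type}(T)$, where $k$ is the number of null-homotopic closed components. With $z\mapsto0$ and $\la\mapsto1$, this defines a homomorphism $\eps$ from $\K$ to the free $\Z[\delta]$-module on the types.

\subsection{Diagrams in a disc}
The \emph{connector} of a tangle diagram in a disc is the pairing of its endpoints. A diagram is \emph{reduced} if it has no closed loops and no self-crossings, and any two arcs cross at most once.

\begin{lemma}\label{disc}
Choose one reduced diagram for each connector. A diagram with $k$ crossings is a linear combination of chosen diagrams with at most $k$ crossings. Two reduced diagrams with the same connector differ by a combination of chosen diagrams with fewer crossings.
\end{lemma}

\begin{proof}
This is the argument of \cite{MW} and \cite[\S5.1]{GH}. Modulo diagrams with fewer crossings, any diagram can be made descending. A descending diagram is a scalar multiple of the descending reduced diagram with the same connector, and the scalar is $1$ if the diagram was reduced. Reduced diagrams minimize the number of crossings for their connector, so induction applies.
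\end{proof}

\section{Reduction to geodesic cables}

In this section $M$ has a Riemannian metric for which $\partial M$ is strictly convex or empty. Let $F_\ell\subseteq\K$ be the span of the tangles of length less than $\ell$. We ignore framings, since they contribute only powers of $\la$.

\subsection{Nets}
A \emph{net} is a finite graph embedded in $M$, with geodesic edges $e$ and integer weights $n_e\ge0$, whose vertices include $P$ and which meets $\partial M$ only in vertices. Its length is $\sum n_e|e|$. It \emph{carries} the tangles that consist, up to isotopy, of $n_e$ parallel strands along each edge $e$ and of arbitrary tangles in small balls around the vertices. Such a tangle can be isotoped to have length arbitrarily close to that of the net, or less.

At a vertex $v$, choose a linear projection of $T_vM$ onto a plane that takes the distinct tangent lines of the edges to distinct lines. As a neighborhood of $v$ take a small cylinder with axis along the kernel, so tall that the edges leave through its side. If $v\in\partial M$, choose the kernel tangent to $\partial M$ and use a half cylinder. Tangles in the cylinder then have diagrams in a disc or half disc, with endpoints in convex position.

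Call a connector at $v$ \emph{straight} if each of its pairs either lies on two opposite half-edges or contains the marked point $v\in P$. Otherwise call it \emph{bent}. By strict convexity there are no opposite half-edges at a boundary vertex.

\begin{lemma}\label{bent}
Given a net of length $\ell$, one can choose a reduced diagram for each bent connector so that any carried tangle containing one of these diagrams lies in $F_\ell$.
\end{lemma}

\begin{proof}
Place the parallel strands very close to the edges. In the cylinder, join the paired endpoints by straight chords, perturbed to be disjoint. The projection is reduced, because the endpoints are in convex position. Compare each chord with the path along the edges through $v$. Up to an error that is small relative to the radius of the cylinder, no chord is longer. At least one chord is shorter by a fixed fraction of the radius.
\end{proof}

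\subsection{Patterns}
\begin{definition}
A \emph{geodesic system} $c$ is a finite set of distinct unoriented primitive closed geodesics, together with geodesic arcs joining the points of $P$ in pairs. A \emph{pattern} $\beta$ on $c$ consists of a nonempty closed braid in the normal bundle of each closed member, and the zero section over each arc. The length of $\beta$ is the sum of the lengths of the members, each multiplied by its number of strands.
\end{definition}

The members of $c$ may meet themselves and each other, but never tangentially. If $\beta$ has length $\ell$, perturb $c$ to a $C^1$-close embedding and insert $\beta$ in a thin tube around it. We call the result a \emph{cable} of $(c,\beta)$ and denote its class in $\K/F_\ell$ by $[c,\beta]$.

\begin{lemma}\label{cable}
The following hold up to powers of $\la$.
\begin{enumerate}
\item $[c,\beta]$ does not depend on the perturbation. It is unchanged when $(c,\beta)$ is deformed with $c$ remaining a geodesic system.
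\item $[c,\beta]$ satisfies the relation $\beta_+-\beta_-=-z\beta_0$ at a crossing of the pattern.
\item Suppose $\beta$ is obtained from a pattern $\alpha$ by inserting closed braids $\beta'$ in thin tubes around its components. If, for all small $\eta>0$, the curves $\exp(\eta\alpha)$ weighted by $\beta'$ have length less than $\ell$, then $[c,\beta]=0$. If these curves form a geodesic system $c_\eta$, then $[c,\beta]=[c_\eta,\beta']$ for small $\eta$.
\end{enumerate}
\end{lemma}

\begin{proof}
View $(c,\beta)$ as a net whose vertices include all multiple points. Isotope $\beta$ so that, in each cylinder, the strands over any one branch of $c$ project to distinct parallel lines. Say that a tangle \emph{follows} $(c,\beta)$ if it is $C^1$-close to $c$, is given by $\beta$ outside the cylinders, and in each cylinder the strands over any one branch have disjoint projections.

In a cylinder, strands over different branches then cross exactly once. So the diagram is reduced, and every connector with fewer crossings is bent. By Lemmas~\ref{disc} and~\ref{bent}, any two tangles that follow $(c,\beta)$ are congruent modulo $F_\ell$.

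Every cable of $(c,\beta)$ can be arranged to follow $(c,\beta)$, and so can every cable of a nearby pair. This gives (1), since length is constant in a family of geodesics.

For (2), apply the skein relation outside the cylinders. The term $T_\infty$ is carried by a net with smaller weight along part of an edge, so it lies in $F_\ell$.

For (3), choose the cylinders small and their projections generic for $\alpha$. For small $\eta$, a thin cable of an embedded approximation to $\exp(\eta\alpha)$ then follows $(c,\beta)$. Both assertions result.
\end{proof}

\subsection{Shortest tangles}
\begin{theorem}\label{short}
Let $N$ be a proper submodule of $\K$, and let $\ell$ be the infimum of the lengths of the tangles not in $N$. Then $F_\ell\subseteq N$, and there is a pattern $\beta$ of length $\ell$ on a geodesic system $c$ with $[c,\beta]\notin N/F_\ell$.
\end{theorem}

\begin{proof}
Call a tangle \emph{bad} if it is not in $N$. Choose bad tangles $T_j$ with lengths tending to $\ell$, whose length measures $\mu_j$ converge weakly to a measure $\mu$ of mass $\ell$. By convexity there is $r_0>0$ such that points at distance at most $2r_0$ are joined by a unique shortest geodesic, with interior disjoint from $\partial M$. In particular, metric balls of radius at most $r_0$ are star-shaped.

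\emph{Step 1: densities.} Fix $x\in M$ and let $r<\min(r_0,d(x,P\setminus\{x\}))$. Let $B_r$ be the closed ball about $x$, let $n_j(r)$ count the points of $T_j$ at distance $r$ from $x$, and put
$$m_x(r)=\mu(B_r),\qquad n(r)=\liminf_j n_j(r).$$
For almost every $r$, each $T_j$ is transverse to the sphere of radius $r$. Shrink $T_j\cap B_r$ radially towards $x$, leaving $n_j(r)$ radial segments behind. This is an isotopy, so $\ell\le|T_j|-\mu_j(B_r)+rn_j(r)$. Passing to the limit, and using the coarea formula and Fatou's lemma for the second inequality, we get
\begin{equation}\label{cone}
m_x(r)\le r\,n(r),\qquad \int_s^r n(t)\,dt\le m_x(r)-m_x(s)
\end{equation}
for almost all $s<r$. Hence $m_x(r)/r$ is nondecreasing. Let $\theta(x)$ be its limit as $r\to0$.

Almost everywhere, $n\ge\theta(x)$, and so $n\ge\lceil\theta(x)\rceil$. By \eqref{cone}, $\theta(x)\ge\lceil\theta(x)\rceil$, so $\theta(x)$ is an integer. For the same reason we cannot have $n\ge\theta(x)+1$ almost everywhere. So there is a radius $\rho$ at which \eqref{cone} holds and $n(\rho)=\theta(x)$. By monotonicity,
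\begin{equation}\label{linear}
m_x(r)=\theta(x)r\qquad(r\le\rho).
\end{equation}
In particular $\theta\ge1$ on the support of $\mu$.

Decrease $\rho$ slightly. Then $\mu_j(B_\rho)\to\theta(x)\rho$, while $\liminf\int_0^\rho n_j\ge\theta(x)\rho$. If $\tau$ is the unit tangent of $T_j$ and $\partial_x$ is the unit radial field from $x$, this says that
\begin{equation}\label{radial}
\int_{B_\rho}\bigl(1-|\langle\tau,\partial_x\rangle|\bigr)\,d\mu_j\longrightarrow0 .
\end{equation}

\emph{Step 2: the limit is a graph.} Let $y$ be a point of the support of $\mu$ with $0<d(x,y)<\rho$. Near $y$, the fields $\partial_x$ and $\partial_y$ are parallel only on the geodesic through $x$ and $y$. By \eqref{radial} for both centers, $\mu$ is supported on that geodesic near $y$.

Fix a small $r$. For $y'$ near $y$, monotonicity and \eqref{linear} give
$$\theta(y')\le m_{y'}(r)/r\le\theta(y)\bigl(1+d(y,y')/r\bigr).$$
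Since the densities are integers, $\theta(y')\le\theta(y)$ for $y'$ close enough to $y$. So near $y$ the measure $\mu$ is at most $\theta(y)/2$ times arc length on the geodesic. Equation \eqref{linear} at $y$ forces equality on both sides of $y$. In particular $y\notin\partial M$.

Thus, in the punctured open ball about $x$, the support of $\mu$ is a union of whole radii. Each has constant weight at least $1/2$, so there are finitely many. By compactness, $\mu$ is arc length on a finite geodesic graph $\varGamma$, with constant weights $w_e$ on the edges and $\sum w_e|e|=\ell$. We include $P$ among the vertices.

\emph{Step 3: the graph carries a bad tangle.} Let $U$ be a thin regular neighborhood of $\varGamma$, and $U'$ a smaller one contained in its interior. The length of $T_j\setminus U'$ tends to zero. Cover this set by the interiors of finitely many balls whose radii have small sum. We can make the closed balls disjoint, since two intersecting balls of radii $r,r'$ lie in one ball of radius $r+r'$.

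For large $j$, each ball either lies in $U$ or misses $U'$. A ball that misses $U'$ meets $T_j$ in a union of closed components, which can be shrunk radially and replaced by a scalar. What remains of $T_j$ is a bad tangle in $U$.

Over a fixed middle segment of an edge $e$, the projection of $U$ onto $e$ has Lipschitz constant close to $1$. By the coarea formula, for large $j$ some normal disc meets $T_j$ transversally in $n_e\le\lfloor w_e\rfloor$ points. Cutting $U$ along one such disc for each edge leaves a ball around each vertex. So the net $(\varGamma,n_e)$ carries a bad tangle. Its length is at most $\ell$, hence equal to $\ell$.

\emph{Step 4: the vertices.} For the bent connectors choose the diagrams of Lemma~\ref{bent}. For a straight connector choose the reduced diagram in which the strands along each line through the vertex are first permuted among themselves, and then run in parallel, different lines passing at different heights. Expand our bad tangle in these diagrams at every vertex, using Lemma~\ref{disc}. Some term is bad, and all its connectors are straight because $F_\ell\subseteq N$.

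Discard the edges of weight zero. At an unmarked vertex, each half-edge now has an opposite one of equal weight. At a point of $P$ there is a single half-edge, of weight one. So the edges form a geodesic system, and the bad term is a cable of it.
\end{proof}

\section{Closed braids in the solid torus}

Let $V$ be a solid torus, with longitudinal coordinate $t$ and meridional coordinate $\varphi$ on $\partial V$, both in $\R/\Z$. Let $\HH_n$ be the $\varLambda$-module generated by isotopy classes of closed $n$-braids in $V$, modulo the relation of Lemma~\ref{cable}(2), and put $\HH=\bigoplus\HH_n$.

Let $A_k$ be the $k$-strand torus knot of slope $1/k$. It is known \cite{Tu,GP} that $\HH_n$ is spanned by the side by side unions of knots $A_{k_1},\dots,A_{k_m}$, indexed by the partitions of $n$. The same is true for their mirror images. For spherical manifolds we need more general spanning sets.

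\subsection{Shells}
A \emph{shell} is a nonempty closed braid in a collar of $\partial V$. If its homology class is $(k,r)$, its \emph{slope} is $r/k$. For a shell $D$ and a possibly empty closed braid $h$, we write $Dh$ for the braid with $D$ outside $h$. A shell is \emph{toric} if it lies in a thin tube around a straight simple closed curve.

Let $\omega:[0,k]\to\R$ be piecewise smooth, with $\omega(0)=0$, $\omega(k)=r\in\Z$, and $\omega(j)\notin\Z$ for integers $0<j<k$. Define a shell $L(\omega)$ as follows. Travel along the curve $\varphi=\omega(t)$ while sinking steadily into the collar. Then go back to the starting point by a \emph{return segment} perpendicular to $\partial V$, tilted slightly to give a braid.

Say that $\omega$ is \emph{low} if $\omega(t)<rt/k$ for $0<t<k$. All low $\omega$ sufficiently close to the linear function give the same knot $X_{k,r}$, which is toric of slope $r/k$. Two such knots of the same slope commute, since they can be put over disjoint annuli.

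\subsection{Spanning sets}
Fix an irrational number $a$. For a partition $\kappa=(k_1,\dots,k_m)$, order the parts so that $\lceil k_ia\rceil/k_i$ is nondecreasing, and set
$$Y_\kappa=X_{k_1,\lceil k_1a\rceil}\cdots X_{k_m,\lceil k_ma\rceil}.$$

\begin{proposition}\label{hecke}
The $Y_\kappa$, for $\kappa$ a partition of $n$, span $\HH_n$.
\end{proposition}

\begin{proof}
Call a shell or a function \emph{steep} if $d\varphi/dt>a$ everywhere on its diagram or graph. Let $\HH^{\le s}$ and $\HH^{<s}$ be the spans in $\HH_n$ of the braids $Dh$ with $D$ steep and of slope $\le s$ and $<s$, respectively.

\emph{(a) If $\omega$ is low and steep, with $r/k=s$, then $L(\omega)h\equiv X_{k,r}h$ modulo $\HH^{<s}$.}
Deform $\omega$ generically, through low steep functions, until it is nearly linear. A crossing change occurs when its graph passes a lattice point $(j,r')$, for then the knot meets its return segment. The smoothing is a product whose outer factor is $L(\omega|_{[0,j]})$. This factor is steep, and has slope $r'/j<s$.

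\emph{(b) Modulo $\HH^{<s}$, the module $\HH^{\le s}$ is spanned by the $X_{k,r}h$ with $r/k=s$.}
Use induction on the number of crossings of $D$. Smoothing a crossing preserves steepness and slope, so we may change crossings freely. Choose a component of $D$ of slope $s'\le s$. After a perturbation, $\varphi-s't$ has a unique maximum on it, not at a crossing. Make the component descending from that point, and put it outside the other components. It becomes a translate of $L(\omega)$ with $\omega$ low and steep. Now apply (a).

\emph{(c) If $r-ka>1$ and $s=r/k$, then $X_{k,r}h\in\HH^{<s}$.}
Choose $a'>a$ so that $[a,a']$ contains no fraction with denominator at most $n$. Let $W_i=L(\omega)$, where $\omega$ has slope $a'$ until just before $t=i$ and then rises to $\lceil ia\rceil$. Let $\SS_j\subseteq\HH_n$ be spanned by the braids containing a spiral that starts at the origin of $\partial V$ and makes $j$ turns with slope $a'$, sinking steadily, while everything else lies inside the spiral except for a return segment to the origin. Put $\SS_n=0$. We claim that
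\begin{equation}\label{spiral}
\SS_j\subseteq\SS_{j+1}+W_{j+1}\HH .
\end{equation}

Cut the solid torus inside the spiral along $t=0$. We obtain a braid on $n-j$ strands. One of its initial points is the end of the spiral, and one of its final points, the \emph{exit}, leads to the return segment. Draw the line of slope $a'$ along the side of the cylinder, starting from the end of the spiral. In the final disc, draw paths from the end of this line to the $n-j$ final points, disjoint apart from their common start. The path to the exit is to run along the boundary in the direction of increasing $\varphi$, and the other paths are to avoid the return segment.

These paths give coset representatives for the Hecke algebra on $n-j$ strands over the Hecke algebra on $n-j-1$ strands. So our braid is a combination of braids in which the first strand runs along the line and then along one of the paths, with the other strands inside. The path to the exit gives an element of $W_{j+1}\HH$. Every other path gives an element of $\SS_{j+1}$. This proves \eqref{spiral}, and hence $\SS_j\subseteq\sum_{i>j}W_i\HH$.

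By (a), $X_{k,r}h$ is congruent to an element of $\SS_{k-1}$. For $i\ge k$ the shell $W_i$ is steep, of slope less than $a+1/i\le a+1/k<s$. This proves (c).

\emph{(d) Conclusion.} We have $\HH_n=\SS_0=\HH^{\le a+1}$, and only finitely many slopes in $(a,a+1]$ can occur. Use induction on $n$ and then on $s$. By (b) and (c), it suffices to treat $X_{k,\lceil ka\rceil}Y_\kappa$, with first factor of slope $s$. If the outer factor of $Y_\kappa$ has slope less than $s$, the two outermost factors form a steep shell of slope less than $s$. Otherwise the product is already in the required order.
\end{proof}

\begin{corollary}\label{gaps}
Let $J$ be a compact interval or a point. Then $\HH_n$ is spanned by the braids $Xh$, with $X$ toric and of slope in $J$, together with one fixed braid $Y_\kappa$ for each partition $\kappa$ of $n$ whose parts all satisfy $kJ\cap\Z=\emptyset$. The numbers of strands of the components of $Y_\kappa$ are the parts of $\kappa$.
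\end{corollary}

\begin{proof}
Take $a<\min J$ so that $[a,\min J)$ contains no fraction with denominator at most $n$. If some part satisfies $kJ\cap\Z\ne\emptyset$, then $\lceil ka\rceil/k\in J$. The outer factor of $Y_\kappa$ then also has slope in $J$.
\end{proof}

\section{Standard tangles}

\begin{proposition}\label{span}
If \eqref{star} holds, then $\K$ is spanned by a family of tangles $T_\tau$, one of each type $\tau$.
\end{proposition}

We use the geometrization theorems of Thurston and Perelman in the following form \cite{Mo,AFW}. If $\pi_2(M)=0$ and every $\Z^2\subseteq\pi_1(M)$ is conjugate into a boundary torus, then one of the following holds:
\begin{enumerate}
\item $M$ is a spherical space form;
\item $M$ is $T^2\times I$ or the twisted $I$-bundle over the Klein bottle;
\item the interior of $M$ has a complete, geometrically finite hyperbolic metric whose cusps are exactly the incompressible boundary tori.
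\end{enumerate}

In each case we shall choose a metric and define \emph{standard} patterns. Those of a given type $\tau$ will be deformations of one another, and $T_\tau$ will be a cable of one of them. (If a type has no standard pattern, take any $T_\tau$.) Suppose that the span $N$ of the $T_\tau$ is proper, and call the patterns supplied by Theorem~\ref{short} \emph{bad}. By Lemma~\ref{cable}(1), no standard pattern is bad. So it suffices to turn a bad pattern into a bad standard one. By Lemma~\ref{cable}(2), we may replace the braid on any geodesic by a suitable member of any spanning set of $\HH_n$.

\subsection{Nonpositive curvature}\label{npc}
In case (3), cut off each funnel along a strictly convex surface near infinity. A cusp has metric $dt^2+e^{-2t}g$ with $g$ flat. For large $t$, replace $e^{-t}$ by a positive function with positive second derivative that attains a minimum, and cut off the cusp beyond the minimum. In case (2), use the metric $dt^2+\cosh^2(t)\,g$ with $|t|\le1$.

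The boundary is now strictly convex. The sectional curvature is negative, except on the planes tangent to finitely many totally geodesic flat tori or Klein bottles, which we call \emph{necks}. Each homotopy class of arcs contains a unique geodesic. Each nontrivial free homotopy class contains a closed geodesic, and by the flat strip theorem two homotopic closed geodesics coincide or are parallel in a neck.

A Klein bottle neck contains exactly two primitive closed geodesics that reverse its orientation. Call these \emph{exceptional}. The other primitive closed geodesics in the necks fall into families of parallel ones, each parametrized by a circle or an open interval. Choose one member of each family. These, the exceptional geodesics, and the primitive closed geodesics outside the necks will be called \emph{preferred}. Every nontrivial unoriented free homotopy class is then uniquely $c^k$, with $c$ preferred, and with $k$ odd if $c$ is exceptional.

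Fix a framing of each preferred geodesic. For an exceptional one, choose it so that the neighboring geodesics in the neck have slope $1/2$. A pattern is \emph{standard} if all its closed geodesics are preferred, each exceptional one carries a braid $Y_\kappa$ of Corollary~\ref{gaps} for $J=\{1/2\}$, and each other one carries a side by side union of knots $A_k$. There is exactly one standard pattern of each type.

Now take a bad pattern, and apply Corollary~\ref{gaps} on the exceptional geodesics. A toric shell of slope $1/2$ can be moved onto a neighboring geodesic by Lemma~\ref{cable}(3). After finitely many such moves, the braids on the exceptional geodesics are standard. Next, by Lemma~\ref{cable}(1), slide the geodesics belonging to each family close to its preferred member, keeping them distinct. Merge them into that member by Lemma~\ref{cable}(3). Finally, expand the braids on the nonexceptional geodesics in unions of knots $A_k$. One of the resulting standard patterns is bad, as required.

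\subsection{Spherical manifolds}
Let $M=S^3/G$, with the round metric. A primitive closed geodesic $c$ lifts to a great circle $C$, whose stabilizer is cyclic of some order $m$. In suitable coordinates on $\mathbb C^2$ we have $C=\{w_2=0\}$, and a generator of the stabilizer is
$$g(w_1,w_2)=(e^{2\pi i/m}w_1,\ e^{2\pi iq/m}w_2),\qquad\gcd(q,m)=1 .$$
For rational $s$, the curve
$$t\mapsto\bigl(\cos\eta\;e^{2\pi it/m},\ \sin\eta\;e^{2\pi i(q/m+s)t}\bigr)$$
projects to a torus knot at distance $\eta$ from $c$. We frame $c$ so that this knot has slope $s$. Its speed is
$$\frac{2\pi}m\bigl(\cos^2\eta+(q+ms)^2\sin^2\eta\bigr)^{1/2}.$$
Put $J_c=\{s:|q+ms|\le1\}$. If $s$ is interior to $J_c$, the knot is shorter than the corresponding multiple of $c$. If $s$ is an endpoint, it is a geodesic. For small $\eta$ this geodesic is primitive, since an element of $G$ preserving circles arbitrarily close to $C$ preserves $C$.

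Among the bad patterns choose one minimizing $\sum n_c^2$, where $n_c$ is the number of strands on $c$. Then:
\begin{equation}\label{dagger}
\parbox{.82\textwidth}{if the braid on $c$ is $Xh$, with $X$ toric of slope $s\in J_c$, then $s$ is an integer endpoint of $J_c$ and $h$ is empty.}
\end{equation}
Indeed, by Lemma~\ref{cable}(3), an interior slope would give $[c,\beta]=0$. For an endpoint slope we could move $X$ onto a new geodesic, which lowers $\sum n_c^2$ outside the stated case. We now treat each $c$ in turn.

\emph{Case 1: $J_c$ contains no integer.} By Corollary~\ref{gaps} and \eqref{dagger}, we may assume that the braid is some $Y_\kappa$ whose parts satisfy $|kq+mr|>k$ for all $r\in\Z$. For such a part, $g^k$ rotates $C$ through $2\pi k/m<\pi$, and the orthogonal circle through a strictly larger angle in $(0,\pi]$. So $C$ is exactly the set of points least displaced by $g^k$. The class of $g^k$ therefore determines $c$ and $k$.

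\emph{Case 2: $J_c$ contains an integer.} Any nonempty braid is toric of any integer slope. By \eqref{dagger}, the integer is an endpoint and $m\ge2$. Changing coordinates, we may take $q=1$, so that $g$ is a scalar and $J_c=[-2/m,0]$. Expand the braid in side by side unions of $k$-strand torus knots of slope $-1/k$. A union of two or more violates \eqref{dagger} with $s=0$. So we have a single knot of slope $-1/n$. By \eqref{dagger} again, either $n<m/2$ or $(m,n)=(2,1)$. The class $\gamma=g^n$ of this knot displaces all points equally, so it does not occur in Case~1.

Call a pattern \emph{standard} if it has the form just described on each of its geodesics, with the choices in Case~1 fixed once for each $c$. It remains to see that two standard patterns of the same type are deformations of one another. They agree on the geodesics of Case~1.

In Case~2, suppose first that $\gamma\ne-1$. Then $\gamma=\exp(\vartheta u)$ for a unique $\vartheta\in(0,\pi)$ and a unique orthogonal complex structure $u$. The circle $C$ lies in a complex line for $u$, and has stabilizer $G\cap\exp(\R u)$. This determines $m$ and $n$. An element of $G$ that preserves a complex line commutes with $\gamma$, because stabilizers are cyclic. It is therefore complex linear, and preserves only two lines unless it is a scalar. So the possible circles $C$ form a 2-sphere with finitely many points removed.

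If $\gamma=-1$, the possible circles are those with stabilizer $\{\pm1\}$. They form the complement, in the 4-dimensional Grassmannian, of finitely many submanifolds of dimension at most two.

In both situations the possible circles form a connected manifold of dimension at least two. We can therefore move the geodesics of one pattern to those of the other, one at a time, keeping them distinct and carrying the knots along. This completes the proof of Proposition~\ref{span}.\qed

\section{Linear independence and torsion}

\subsection{Independence}
\begin{proposition}\label{indep}
If \eqref{star} holds, then tangles of pairwise distinct types are linearly independent over $\varLambda$.
\end{proposition}

\begin{proof}
Let $\mathbb F=\Q(\delta)$ and $\mathbb A=\mathbb F[[z]]$. Map $\varLambda$ to $\mathbb A$ by sending $\la$ to the root of $\la^2+z(\delta-1)\la-1$ with constant term $1$. This map is injective, since the quadratic is irreducible over $\Q(z,\delta)$.

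We show that every $\varLambda$-linear map $f:\K\to\mathbb A/z^k$, $k\ge1$, lifts to $\mathbb A/z^{k+1}$. This suffices. Given a nontrivial relation $\sum a_\tau T_\tau=0$, choose a coefficient $a_\sigma$ of least order in $z$. The coefficient of $\sigma$ in $\eps$ is a map $\K\to\mathbb A/z$. Lifting it to $\mathbb A$ and applying it to the relation gives a contradiction.

Fix a compact 1-manifold $S$ with boundary identified with $P$. Let $\mathcal X$ be the space of smooth maps $S\to M$ that agree with a fixed embedding near $\partial S$ and take the interior of $S$ into the interior of $M$. For an embedding $x\in\mathcal X$, let $E_x$ be the set of functions $u$, from the framings of $x$ to $\mathbb A/z^{k+1}$, that lift $f$ and satisfy the curl relation. It is an affine line over $z^k\mathbb A/z^{k+1}\cong\mathbb F$.

A generic path in $\mathcal X$ consists of isotopies and crossing changes. Transport $u$ along isotopies in the obvious way, and across a crossing change by the rule
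$$u(T_+)-u(T_-)=z\bigl(f(T_\infty)-f(T_0)\bigr).$$
The right side is well defined modulo $z^{k+1}$, and transport commutes with translation by $\mathbb F$.

A generic disc in $\mathcal X$ meets only two strata of codimension two: maps with two transverse double points, and injective maps with one cusp. Transport around the first is trivial, because $f$ satisfies the skein relation at the other double point. A loop around a cusp creates a curl, changes its crossing, and removes it. Transport around it is trivial because $\la\inv-\la=z(\delta-1)$ and $f(T\sqcup\bigcirc)=\delta f(T)$. So transport defines a monodromy homomorphism $\pi_1(\mathcal X,x)\to\mathbb F$.

We claim that the monodromy vanishes. Since $\pi_2(M)=0$, the group $\pi_1(\mathcal X,x)$ is the product of the centralizers $Z(\gamma)$ of the classes $\gamma$ of the closed components. The monodromy vanishes on any loop that is freely homotopic to a loop of framed embeddings.

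If $\gamma=1$, carrying a small round circle along a loop that misses the other components realizes any element of $Z(\gamma)$ in this way. If $\gamma\ne1$, then by \eqref{star} and the description in Section~5, $Z(\gamma)$ has a subgroup of finite index that contains $\gamma$ and is either $\langle\gamma\rangle$ or the group of a boundary torus disjoint from $P$. The element $\gamma$ is realized by rotating the parameter. In the torus case, put the component in a collar of the torus that misses all the other components, and translate it. As $\mathbb F$ is torsion-free, the claim follows.

Thus over each component of $\mathcal X$ the parallel sections of $E$ form an affine line. The finite group $\pi_0\mathrm{Diff}(S,\partial S)$ permutes these lines. The stabilizer of a component acts on its line by translations, hence trivially. So we may prescribe a lift on one tangle in each homotopy class of unparametrized tangles, and transport extends it to a function $\tilde f$ satisfying the skein and curl relations.

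Make these choices by induction on the number of null-homotopic circles, so that $\tilde f(T\sqcup\bigcirc)=\delta\tilde f(T)$ for one $T$ in each class. Both sides change by the same amount at a crossing change, so the equation holds for all $T$. Hence $\tilde f$ is the required lift.
\end{proof}

\subsection{Sweeping a torus}
Let $\gamma_t$ be a loop of oriented closed curves, sweeping out a singular torus. Let $\alpha$ be an oriented closed curve, not null-homotopic, and transverse to this torus. Define
$$B=\sum_x\iota_x\bigl([\gamma_x\alpha_x]-[\gamma_x\inv\alpha_x]\bigr).$$
Here $x$ runs over the intersection points, $\iota_x$ is the intersection sign, $\gamma_x$ and $\alpha_x$ are the two loops based at $x$, and brackets denote unoriented free homotopy classes.

\begin{lemma}\label{sweep}
If $B$ has a nonzero coefficient on a nontrivial class other than $[\alpha]$, then $\K$ has a nonzero element annihilated by $z$.
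\end{lemma}

\begin{proof}
Let $T$ be the union of $\alpha$, $\gamma_0$ and some fixed arcs with boundary $P$. Move $\gamma_t$ generically once around its loop, and add up the skein relations. We get $(\la^k-1)T=zy$, where $k$ records the change of framing and $y$ is a signed sum of smoothings.

The smoothings of crossings with $\alpha$ contribute $\pm B$, together with the fixed arcs, to $\eps(y)$. All the other smoothings, and $T$ itself, have $\alpha$ as a component. Since $\la^2-1=-\la z(\delta-1)$, we can write $(\la+1)(\la^k-1)=zb$ with $b\in\varLambda$. Then $z$ annihilates $(\la+1)y-bT$, and the image of this element under $\eps$ is nonzero.
\end{proof}

\subsection{Torsion}
\begin{proposition}\label{torsion}
If \eqref{star} fails, then $\K$ has a nonzero element annihilated by $z$.
\end{proposition}

\begin{proof}
Put $G=\pi_1(M)$. By the sphere theorem, the torus decomposition and geometrization \cite{AFW}, one of the following five cases holds. In Cases 2--4 we use an incompressible singular torus with group $H\ni\gamma$. Its lifts to the universal cover are indexed by the cosets $gH$. Up to a positive factor, the lift $gH$ contributes to $B$ the term $[g\gamma g\inv\alpha]-[g\gamma\inv g\inv\alpha]$, multiplied by its intersection number with a lift of the path $\alpha$.

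\emph{Case 1: $M$ contains a sphere that is nontrivial in $\pi_2(M)$.} Sweep a finger of $\gamma$ over the sphere. If the sphere is nonseparating, let $\gamma=\alpha$ cross it once. Then $B=\pm([\alpha^2]-[1])$. If it separates, it splits $G$ as a nontrivial free product. Take $\gamma=\alpha=ab$, with $a,b$ nontrivial elements of the two factors. Then
$$\pm B=[abab]-[1]-[a^2b^2]+[b\inv a\inv ba].$$
The word $abab$ has cyclically reduced length four, while $\alpha$ and the negative terms have length at most two. So Lemma~\ref{sweep} applies.

\emph{Case 2: $M$ is Seifert fibered over a closed Euclidean orbifold or a hyperbolic orbifold.} The group $G$ acts on the Euclidean or hyperbolic plane, with no reflections. Let $\gamma$ and $\alpha$ act as translations, and use the vertical torus over the axis of $\gamma$. The terms of $B$ come from the crossings of one period of the axis of $\alpha$ with the images of the axis of $\gamma$ under elements $g$.

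At a crossing with acute angle $\vartheta$, the larger of the translation lengths of the two terms exceeds that of $\alpha$, and is a strictly decreasing function of $\vartheta$. If $g$ preserves the orientation of the plane, the sign of this longer term depends only on whether the crossing line is turned to the left or to the right of the axis of $\alpha$. So it suffices that the crossings of least angle all come from orientation-preserving elements and all turn the same way.

In the Euclidean case, choose $\gamma$ in a direction preserved by no orientation-reversing element, and choose $\alpha$ nearly but not exactly parallel to it. The least angle occurs only for elements $g$ with linear part $\pm1$, so the condition holds.

In the hyperbolic case, start with any two translations $\gamma,b$ whose axes cross. Replace $b$ by a high power, so that $b(\gamma^+)$ and $b\inv(\gamma^-)$ lie on opposite sides of the axis $l$ of $\gamma$. Here $\gamma^\pm$ are the endpoints of $l$. Put $\alpha=\gamma^nb\gamma^n$. As $n\to\infty$, the endpoints of its axis approach those of $l$ from opposite sides. So the two axes cross, at an angle tending to zero.

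The axis of $\alpha$ stays uniformly close to a chain of long segments on the lines $\alpha^il$. Distinct images of $l$ can remain within a given distance of each other only along segments of bounded length. Hence, for large $n$, the crossings of least angle are exactly those with the lines $\alpha^il$. The condition therefore holds, provided no glide reflection preserves $l$.

This proviso can be arranged. The crossing points of least angle form a single $\langle\alpha\rangle$-orbit. A glide reflection along the axis of $\alpha$ would permute them, so its product with some power of $\alpha$ would be a reflection. Hence there is no such glide reflection, and we repeat the construction with this $\alpha$ as the new $\gamma$.

\emph{Case 3: $M$ is a Sol manifold.} The fiber group $H\cong\Z^2$ is normal, with quotient $\Z$ or $D_\infty$. We write it additively. The subgroup $G^+$ of elements acting on $H$ with determinant $1$ acts by powers of a hyperbolic matrix. The other elements act by reflections, and reverse the coorientation of the fibers. Their fixed lines accumulate only at two directions, so we can choose $\gamma\in H$ with
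$$g\gamma\ne-\det(g)\,\gamma\qquad\text{for all }g\in G .$$
This says that at most two pairs of elements are not conjugate in $G^+$. Polycyclic groups are conjugacy separable \cite{Se}, so the inequalities persist modulo $mH$ for some $m$.

The group $G/mH$ is virtually cyclic. Choose $\alpha\in G^+$ whose image generates an infinite cyclic normal subgroup. This image commutes with $G^+$ and is inverted by the other elements. So for $x,x'\in H/mH$, we have $[x\alpha]=[x'\alpha]$ in $G/mH$ if and only if $x'=\det(g)\,gx$ for some $g$. The lifts crossed by $\alpha$ have intersection signs $\det(g)$, up to a common sign. Therefore $B$ maps to a nonzero multiple of $[\gamma\alpha]-[(-\gamma)\alpha]$. These two classes differ from each other, from $[\alpha]$ and from $[1]$.

\emph{Case 4: $M$ is irreducible, is not a Sol manifold, and has a nontrivial torus decomposition.} Consider the action of $G$ on the Bass--Serre tree. If a nontrivial element fixes two edges at a vertex, the corresponding piece is Seifert fibered. The element is then a power of the fiber, unless the piece is the twisted $I$-bundle over the Klein bottle. Fibers of adjacent pieces do not match, for either fibration of that bundle. Consequently:
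\begin{enumerate}
\item[(i)] a nontrivial element fixes no segment with more than four edges (compare \cite{WZ});
\item[(ii)] a rank two subgroup of the stabilizer $H$ of an edge $e$ fixes another edge $ge$ only across a Klein bottle piece, and then $g$ acts on $H$ by a reflection.
\end{enumerate}

Take the axis $l$ of a hyperbolic element. By (i), and since $G$ is torsion-free, its stabilizer is infinite cyclic. Let $\alpha$ be a generator, and let $e$ be an edge of $l$, with stabilizer $H$.

Suppose that $x$ and $y$ each fix an edge of $l$, and that $g$ conjugates $x\alpha^k$ to $(y\alpha^k)^{\pm1}$, with $k\ge12$. We claim that $y$ is conjugate to $x$ by a power of $\alpha$. The axes of $x\alpha^k$ and $y\alpha^k$ have fundamental segments on $l$, each of $k$ periods of $\alpha$. After multiplying $g$ by a power of $y\alpha^k$, we may assume that $g$ maps at least half of the first segment into the second. By (i), $g\alpha g\inv=\alpha^{\pm1}$, so $g\in\langle\alpha\rangle$. Hence the exponent is $+1$ and $gxg\inv=y$, as claimed.

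By (i) and (ii), the elements $\gamma\in H$ with $g\gamma g\inv=\gamma^{\pm1}$ for some edge $ge\ne e$ of $l$ lie in finitely many subgroups of rank at most one. Choose $\gamma\ne1$ outside these subgroups, and form $B$ for the curve $\alpha^k$. By the claim, the class $[\gamma\alpha^k]$ arises only from the $k$ edges $\alpha^ie$, each time with the same sign. It differs from $[\alpha^k]$, so Lemma~\ref{sweep} applies.

\emph{Case 5: $M$ is of kind (2) or (3) in Section~5, and an incompressible boundary torus $\varSigma$ meets $P$; if $M=T^2\times I$, both boundary tori meet $P$.} Translate an essential curve $\gamma$ around a torus parallel to $\varSigma$, and repeat the proof of Lemma~\ref{sweep} with an arc $w$ starting on $\varSigma$ in place of $\alpha$. Only crossings with $w$ change the homotopy class of $w$, so we need only consider those.

If $P\not\subseteq\varSigma$, let $w$ end on another boundary component. The sum is then $\gamma w-\gamma\inv w\ne0$. If $P\subseteq\varSigma$, then $M\ne T^2\times I$, so $\pi_1(\varSigma)$ is not central in $G$. Choose $\gamma$ and $w$ that do not commute. The sum is $\gamma w-\gamma\inv w-w\gamma+w\gamma\inv$, and $\gamma w\ne w$ has a positive coefficient.
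\end{proof}

\section{Freeness of tangle modules}

\subsection{The Kauffman relations}
\begin{theorem}\label{main}
Let $M$ be a compact connected oriented 3-manifold with no sphere in its boundary, and let $P\subseteq\partial M$ consist of an even number of framed points. The following are equivalent.
\begin{enumerate}
\item $(M,P)$ satisfies \eqref{star}.
\item There are tangles $T_\tau$, one of each type, that form a basis of $\K_R(M,P)$ for every $R$.
\item $\K_\varLambda(M,P)$ is a free $\varLambda$-module.
\item Multiplication by $z$ is injective on $\K_\varLambda(M,P)$.
\end{enumerate}
When these conditions hold, the cables of standard patterns from Section~5 form such a basis.
\end{theorem}

\begin{proof}
Assume (1). Propositions~\ref{span} and~\ref{indep} give a basis over $\varLambda$, and tensoring with $R$ gives (2). Every type has a standard pattern, since the cables of standard patterns already span. Clearly (2) implies (3), and (3) implies (4) because $\varLambda$ is a domain. By Proposition~\ref{torsion}, (4) implies (1).
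\end{proof}

\begin{corollary}
For a closed connected oriented 3-manifold $M$, the module $\K_\varLambda(M,\emptyset)$ is free if and only if $M$ is hyperbolic or spherical. In that case $\K_R(M,\emptyset)$ is isomorphic, as a module, to the polynomial ring over $R$ on the nontrivial conjugacy classes of $\pi_1(M)$ taken up to inversion.
\end{corollary}

\begin{corollary}
If \eqref{star} holds, any assignment of values in $R$ to the tangles $T_\tau$ extends uniquely to an $R$-valued invariant satisfying the Kauffman relations.
\end{corollary}

For $R$ a ring of Laurent polynomials, this answers the question in \cite{Kal} affirmatively for the atoroidal rational homology spheres considered there.

\begin{corollary}
Let $\varSigma$ be a compact connected oriented surface other than a sphere or a disc, and let $n\ge1$. The Kauffman algebra of $(n,n)$-tangles in $\varSigma\times I$ is free over every $R$ if and only if $\varSigma$ is not the closed torus.
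\end{corollary}

When $\varSigma$ is an annulus, a type is a colored Brauer diagram together with a monomial in the loop parameters $q_r$ of \cite{GH}. We recover the freeness over $\varLambda$ of the generic affine tangle algebra studied there.

\subsection{The HOMFLYPT relations}
Now orient the tangles, and give the points of $P$ signs with sum zero. Use the skein relation $T_+-T_-=-zT_0$ and the ring relation $\la\inv-\la=z\delta$, and define types by oriented homotopy classes.

\begin{theorem}\label{homfly}
Theorem~\ref{main} holds for the resulting HOMFLYPT modules.
\end{theorem}

\begin{proof}
Lemma~\ref{disc} and Section~3 apply to oriented diagrams and patterns, with one change in Lemma~\ref{cable}(2). At a crossing of oppositely directed strands of a pattern, the oriented smoothing lies in $F_\ell$, so the crossing can be changed freely. Thus the braid on a geodesic amounts to a pair $\beta^+,\beta^-$ of closed braids running in the two directions. Each satisfies the relation of $\HH$, and either can be placed outside the other.

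In Section~5, apply each expansion to $\beta^+$ and $\beta^-$ in turn, putting the one under consideration outermost. On a nonexceptional geodesic in a neck, first move $\beta^+$ and $\beta^-$ onto distinct parallels. Then use families of oriented geodesics, with geometrically distinct preferred members. In spherical Case~1 we obtain a pair of braids $Y_\kappa,Y_{\kappa'}$. In spherical Case~2, \eqref{dagger} shows that one of $\beta^\pm$ is empty. The orientation of $C$ is then determined by $\gamma$ unless $\gamma=-1$, and for $\gamma=-1$ we use the oriented Grassmannian, which is also connected.

The proof of Proposition~\ref{indep} is unchanged once the terms $T_\infty$ are omitted and $\delta-1$ is replaced by $\delta$.

In Lemma~\ref{sweep}, $B$ is replaced by $\sum\iota_x[\gamma_x\alpha_x]$. After forgetting orientations, the old $B$ is the difference of two such sums, for $\gamma$ and for $\gamma\inv$. So one of them has the required nonzero coefficient in Cases 1--4. In Case~5, the ends of $w$ can be chosen with opposite signs, and the sum is $\gamma w$ or $\gamma w-w\gamma$.
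\end{proof}

\begin{corollary}
Let $M$ be a submanifold of a rational homology sphere, and suppose that $(M,\emptyset)$ satisfies \eqref{star}. Then the HOMFLYPT module of unframed links in $M$ over $\Z[v^{\pm1},z^{\pm1}]$, as defined in \cite{P2}, is free and isomorphic to the symmetric algebra on the nontrivial conjugacy classes of $\pi_1(M)$. In particular, Przytycki's conjecture holds for hyperbolic and spherical manifolds.
\end{corollary}

\begin{proof}
Let $w(L)$ be the integer part of the rational self-linking number of a framed link $L$. After inverting $z$, setting $v=\la\inv$ and changing the sign of $z$, the map $L\mapsto\la^{-w(L)}L$ identifies the unframed module with the framed one. Now apply Theorem~\ref{homfly}.
\end{proof}

\end{document}
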